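\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\def\eps{\varepsilon}

\begin{document}

\title{Online Stochastic Packing with Many Resources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study online packing linear programs with $m$ resources and $n$ agents who
arrive in random order. Feldman, Henzinger, Korula, Mirrokni and Stein showed
that one price vector, trained on the first $\eps n$ agents, is
$(1-O(\eps))$-competitive when each capacity is about $m\log n/\eps^3$ times
the largest request. Later algorithms reduced $m$ to $\log m$, but they gave
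up the fixed prices. Our main result is that a single price vector, with
polynomially small random perturbations for breaking ties, needs capacities of
only $O(\log^3(m\log n/\eps)/\eps^3)$. We then turn to unrestricted
algorithms and obtain the ratio $1-O(\sqrt{p\kappa})$ whenever every request,
measured relative to the capacities, has $\ell_p$-norm at most $\kappa$. This
contains the $1-O(\sqrt{(\log d)/B})$ bound of Kesselheim, Radke, T\"onnis
and V\"ocking as a special case, and does not depend on the number of
resources that a request uses.
\end{abstract}

\section{Introduction}

A simple way to allocate scarce resources online is to watch the demand for a
while, set a price for each resource, and let every later customer buy what
they like. Such a rule keeps no state, and it works in whatever order the
later customers come. This paper asks how large the supply must be, as a
function of the number of resources, for this rule and for online allocation
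in general to be nearly optimal.

The setting is the class of packing linear programs (PLP) of Feldman et
al.~\cite{FHKMS}. There are $m$ \emph{resources} with known capacities $c_j$,
and a set $I$ of $n\ge3$ \emph{agents}. Agent $i$ has a set $O_i$ of at most
$q$ \emph{options}. Option $o$ has value $w_{io}\ge0$ and uses $a_{ioj}\ge0$
units of resource $j$. The agents arrive in uniformly random order, and $n$ is
known. On arrival an agent reveals its options and is irrevocably given at
most one of them. We compare the total value with the fractional offline
optimum $\opt$, and we write $B=\min_{i,o,j}c_j/a_{ioj}$.

The training-based algorithm of~\cite{FHKMS} computes prices from the first
$\eps n$ agents. Each later agent receives an option that maximizes value
minus price, and ties are removed by a random perturbation of the values. The
main theorem of~\cite{FHKMS} says that this is $(1-O(\eps))$-competitive with
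high probability if
\[
 \max_{i,o}\frac{w_{io}}{\opt}\le\frac{\eps}{(m+1)\ln(nq)}
 \qquad\text{and}\qquad
 \frac1B\le\frac{\eps^3}{(m+1)\ln(nq)} .
\]
It is now known that $B$ of order $\log m/\eps^2$ is necessary~\cite{AWY} and
sufficient~\cite{KRTV,GM,AD} for general online algorithms. However, the
algorithms with logarithmic dependence on $m$ solve a new LP for every agent,
keep changing the prices, or draw a rule for each agent from a long learned
list. For a single price vector, all the guarantees we know of are at least
linear in $m$~\cite{FHKMS,AWY,MR,TW}. They rest on uniform convergence over
an $m$-dimensional family of prices. We show that a different training
procedure improves the dependence on $m$ exponentially.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_*>0$ with the following property. Let
$\eps,\delta\in(0,1/10]$ and $L=\ln\frac{m\ln n}{\eps\delta}$. The algorithm
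of Section~\ref{sec:ptas} computes one price vector from the first
$\lceil\eps n\rceil$ agents, and is $(1-O(\eps))$-competitive with probability
at least $1-\delta$, provided that
\[
 \text{\rm(1)}\ \ \max_{i,o}\frac{w_{io}}{\opt}\le\frac{\eps}{\ln(1/\delta)}
 \qquad\text{and}\qquad
 \text{\rm(2)}\ \ \max_{i,o,j}\frac{a_{ioj}}{c_j}\le\frac{c_*\eps^3}{L^3}.
\]
Under {\rm(2)} alone, its expected value is at least $(1-10\eps-\delta)\opt$.
\end{theorem}

Thus $m$, $n$ and $q$ disappear from the first condition. In the second, $q$
disappears and $n$ enters only through $\ln\ln n$. With $O(\log\log(1/\eps))$
price vectors, $\eps^3$ improves to $\eps^2$ up to logarithmic factors
(Corollary~\ref{cor:few}).

Some tie-breaking is needed, since all agents may be identical. The
perturbation of~\cite{FHKMS} may be infinitesimal, whereas ours has a definite
size. That size enters only through its logarithm. For any $\eta\le\eps$,
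replacing $\eps$ by $\eta$ inside $L$ lets us use a perturbation that, with
high probability, changes the value of every feasible allocation by at most
$\eta\,\opt$.

Our second result improves on the best bound for unrestricted algorithms.
Kesselheim et al.~\cite{KRTV} obtain the ratio $1-O(\sqrt{(1+\ln d)/B})$ when
every option uses at most $d$ resources. Here a resource counts fully towards
$d$ however little of it is used. We show that only a norm of the request
matters.

\begin{theorem}\label{thm:norm}
Let $p\ge1$ and $\kappa>0$ be given, and suppose that every option satisfies
$\big(\sum_j(a_{ioj}/c_j)^p\big)^{1/p}\le\kappa$. The algorithm of
Section~\ref{sec:norm} always respects the capacities, and its expected value
is at least $(1-106\sqrt{p\kappa})\,\opt$.
\end{theorem}

For $p=1+\ln d$ we may take $\kappa=e/B$, which recovers the bound
of~\cite{KRTV}. The order $\sqrt{p\kappa}$ of the loss cannot be improved.
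Indeed, every algorithm loses $\Omega(\sqrt{(\log m)/B})$ on some
instance~\cite{AWY}, and for $m=\lceil e^p\rceil$ all instances have
$\kappa=O(1/B)$. For bounded $p$, the $\Omega(1/\sqrt B)$ loss for one
resource~\cite{Kleinberg} already shows this.

\subsection{Applications}

In \emph{online routing} the resources are edges and the options are paths.
In a \emph{combinatorial auction} the resources are goods and the options are
bundles. In both problems $q$ can be exponential; for $q=2^m$, the condition
of~\cite{FHKMS} asks for more than $m^2/\eps^3$ units of each resource. By
Theorem~\ref{thm:main}, fixed tolls or item prices can be learned when the
supply is polylogarithmic in $m$.

\medskip
In \emph{display ad allocation} the resources are advertisers' contracts. A
condition linear in $m$ requires every contract to contain more impressions
than there are advertisers. This fails on the largest data set
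of~\cite{FHKMS}, which has $2585$ advertisers and about $580$ impressions per
advertiser. Theorem~\ref{thm:main} covers the regime $B\ll m$ asymptotically,
although our constants are far from practical.

\medskip
Theorem~\ref{thm:norm} helps when an option loads a few resources heavily and
many lightly, as a flow spread over a network may do. Suppose that the $k$th
largest relative size in each option is at most $1/(kB)$. Then $p=2$ gives the
ratio $1-O(1/\sqrt B)$ for every $m$. Since $d$ may equal $m$, the earlier
bounds approach $1$ only when $B\gg\log m$.

\subsection{Other Related Work}

Training prices on a sample goes back to Devanur and Hayes~\cite{DH}. Agrawal,
Wang and Ye~\cite{AWY} need $B$ of order $m\log(n/\eps)/\eps^3$ for one price
vector, and save a factor $1/\eps$ with $O(\log(1/\eps))$ price vectors. For
agents with a single option, Molinaro and Ravi~\cite{MR} replace
$m\log(n/\eps)$ by $m^2\log(m/\eps)$. Teng and Wang~\cite{TW} learn a static
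price vector for independent, non-identical agents from
$\widetilde O(m/\eps^2)$ samples of each agent. They assume that ties have
probability zero, and they use no perturbation.

Gupta and Molinaro~\cite{GM} and Agrawal and Devanur~\cite{AD} obtain
logarithmic dependence on $m$ by updating the prices after every arrival.
Ghuge, Singla and Wang~\cite{GSW} use dynamic prices in a single-sample model.
The best bound for training once is due to Faw, Singla and Wang~\cite{FSW}.
Given a random $\rho$ fraction of the agents in advance, they need $B$ of order
$\log(m/\eps)/(\rho\eps^2)$, and they show that this is essentially tight.
They simulate a random-order algorithm on the sample, and serve each agent
from a random intermediate state of the simulation. Our
Theorem~\ref{thm:train} has $L^3$ in place of their logarithm, and serves all
agents from one price vector.

The proof of Theorem~\ref{thm:main} builds on the \emph{recursive
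regularization} of Allen-Zhu~\cite{AZ}. Foster et al.~\cite{Foster} combined
it with empirical minimization to make a gradient small in Euclidean norm,
using a sample whose size depends only logarithmically on the smoothness.
Bassily, Guzm\'an and Menart~\cite{BGM} give a non-Euclidean version for
saddle point problems. We need every coordinate of the gradient to be small
relative to a capacity that may be far below $n$. For this we use regularizers
with bounded derivatives and a separate adaptive width for each resource. The
stability of choices under Laplace noise is familiar from~\cite{KV}, and the
schedule in Corollary~\ref{cor:few} is of the kind used for batched
bandits~\cite{PRCS}.

The algorithm for Theorem~\ref{thm:norm} takes its tentative choices, and the
idea of exposing the order backwards, from~\cite{KRTV}. What we add is the
admission rule and the analysis by size classes. For offline packing, Chekuri,
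Quanrud and Torres~\cite{CQT} give bounds in terms of the $\ell_1$-norms of
the columns.

\section{A Training-based PTAS for Many Resources}\label{sec:ptas}

We scale all capacities to $1$ and write $a_{io}=(a_{ioj})_j$. Every agent
gets a null option, with value and size zero. Let $w_{\max}$ and $a_{\max}$ be
the largest value and the largest size. For $\beta\in\mathbb R^m$, the
\emph{utility} of agent $i$ is $u_i(\beta)=\max_o(w_{io}-\beta\cdot a_{io})$.
The linear program and its dual are
\[
 \max_{x\ge0}\Big\{\sum_{i,o}w_{io}x_{io}\ :\ \sum_o x_{io}\le1\ \ \forall i,
 \quad\sum_{i,o}a_{ioj}x_{io}\le1\ \ \forall j\Big\}
 \ =\ \min_{\beta\ge0}\ \sum_iu_i(\beta)+\sum_j\beta_j .
\]
We write $\opt(Q)$ for the optimum restricted to a set $Q$ of agents.

We describe the algorithm in a slightly more general form. It trains on the
first $n_0$ agents and serves the set $Q$ of the next $n_1$ agents, where
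$1\le n_0\le n_1$. Let $0<\eta\le\eps\le1/10$ and $0<\delta\le1/10$, let $c_0$
be a small absolute constant, and put
\begin{gather*}
 L=\ln\frac{m\ln n}{\eta\delta},\qquad
 \bar a=\frac{c_0\eps^2}{L^3}\cdot\frac{n_0}{n_1},\qquad
 \ell=\ln\frac{4nm}{\delta},\\
 T=\Big\lceil4\ln\frac{2^{15}m^3\ell}{\eps\eta\delta}\Big\rceil=O(L),\qquad
 \gamma=\frac{\eps}{T+1},\qquad N=\Big\lfloor\frac{n_0}{T+1}\Big\rfloor .
\end{gather*}
To find the scale of the prices, define for $t\ge0$ and $A\subseteq I$
\[
 f_i(t)=\max\{\|a_{io}\|_\infty:\ w_{io}>t\|a_{io}\|_\infty\},\qquad
 f_A(t)=\frac{n_1}{|A|}\sum_{i\in A}f_i(t),
\]
where $\max\emptyset=0$. These are nonincreasing, right-continuous step
functions that vanish for large $t$. The algorithm is as follows.

\begin{enumerate}
\item Split the first $(T+1)N$ agents into consecutive batches
$S_0,\dots,S_T$ of size $N$.

\item Let $\hat t=\min\{t\ge0:f_{S_0}(t)\le1/8\}$, $R=32m\hat t$ and
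$\tau=\eta\hat t/(128m\ell)$. For each later agent $i$ draw a vector $\xi_i$
of $m$ independent variables with density $e^{-|x|/\tau}/(2\tau)$. The
\emph{perturbed value} of option $o$ is $w_{io}-\xi_i\cdot a_{io}$.

\item For each resource $j$, start with the price $\beta^0_j=0$, the
\emph{width} $\sigma^0_j=R$, and the \emph{supply curve}
$h^0_j(x)=1-4\eps+\gamma x/R$ on $[0,R]$.

\item For $k=1,\dots,T$, let $\beta^k$ be the minimizer over $[0,R]^m$ of
\[
 \frac{n_1}{N}\sum_{i\in S_k}u_i(\beta+\xi_i)
 +\sum_j\int_0^{\beta_j}h^{k-1}_j(x)\,dx ,
\]
and for each $j$ set
\[
 \sigma^k_j=\frac{\sigma^{k-1}_j+|\beta^k_j-\beta^{k-1}_j|}{2},\qquad
 g^k_j(x)=\frac{\gamma\,(x-\beta^k_j)}{2\sigma^k_j+|x-\beta^k_j|},\qquad
 h^k_j=h^{k-1}_j+g^k_j .
\]

\item Post the prices $\beta^T$. Each agent of $Q$ chooses an option that
maximizes its perturbed value minus $\beta^T\cdot a_{io}$, and receives it if
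it fits.
\end{enumerate}
In the degenerate cases $n_1\bar a\le1$ and $\hat t=0$, we post zero prices,
use no perturbation, and break ties in favor of the null option.

Step 4 solves the dual on one batch, except that the supply of resource $j$ at
price $x$ is $h^{k-1}_j(x)$ instead of $1$. It then makes the supply curve
steeper near the price just found. Where the supply is steep, a sampling error
in the demand moves the price only a little, so the next batch locates the
prices more accurately. Each round gains a constant factor in accuracy and
changes the supply by at most $\gamma$.

\begin{theorem}\label{thm:train}
If $a_{\max}\le\bar a$, then with probability at least $1-\delta$ the options
chosen by the agents of $Q$ are jointly feasible, their total unperturbed
value is at least $(1-8\eps)\opt(Q)$, and
$\|\xi_i\|_\infty\le\eta\,\opt(Q)/m$ for all $i$.
\end{theorem}

The conclusion does not involve the order within $Q$, which may therefore be
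chosen by an adversary.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:train}}

If $n_1\bar a\le1$, no capacity can be exceeded and Theorem~\ref{thm:train} is
trivial. Otherwise $n_0>L^3/(c_0\eps^2)\ge T+1$, and so $N\ge n_0/(2T+2)$. Fix
$\theta=10^{-5}$. Since $T=O(L)$, we can choose $c_0$ so that
\begin{equation}\label{eq:alpha}
 \bar a\,n_1/N\le\theta^2\gamma^2 .
\end{equation}
We use the following standard form of the Chernoff bound.

\begin{lemma}\label{lem:chernoff}
Let $X_i\in[0,\alpha]$ be finitely many independent variables, and let $A$ be
an independent, uniformly random set of indices of a fixed size. Let
$X=\sum_{i\in A}X_i$ and $\mu=\E X$. Then
$\E e^{\lambda(X-\mu)}\le e^{\lambda^2\alpha\mu}$ for $|\lambda|\le1/\alpha$.
Moreover, $\Pr[|X-\mu|\ge\zeta M]\le2e^{-\zeta^2M/(4\alpha)}$ for $M\ge\mu$
and $0<\zeta\le1$.
\end{lemma}
\begin{proof}
We have $\E e^{\lambda X_i}\le1+(\lambda+\lambda^2\alpha)\E X_i$. By
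Maclaurin's inequality, $\E e^{\lambda X}$ is at most the $|A|$th power of the
average of the numbers $\E e^{\lambda X_i}$. It is therefore at most
$e^{(\lambda+\lambda^2\alpha)\mu}$. For the tail bound take
$\lambda=\pm\zeta/(2\alpha)$.
\end{proof}

By an \emph{estimate} we mean a sum $\frac{n_1}{|A|}\sum_{i\in A}X_i$ of this
kind with $|A|\ge N$ and $X_i\in[0,\bar a]$. By~\eqref{eq:alpha} its terms are
at most $\theta^2\gamma^2$. An estimate with mean $\mu$ is \emph{bad} if it
differs from $\mu$ by more than $\frac{\eps}{32}\max\{1,\mu\}$. This has
probability at most
\[
 2\exp\Big(-\frac{(T+1)^2}{4096\,\theta^2}\Big)\ \le\
 \delta_0:=\frac{\delta}{2(m+T+5)} .
\]
Let $I_k=I\setminus(S_0\cup\dots\cup S_k)$. Note that $Q\subseteq I_k$, and so
$|I_k|\ge N$.

\begin{lemma}\label{lem:scale}
With probability at least $1-(T+5)\delta_0$, we have $\hat t\le32\,\opt(Q)$
and $f_A(\hat t)\le1/4$ for all $A\in\{I_0,\dots,I_T,Q\}$.
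\end{lemma}
\begin{proof}
Let $t_1=\min\{t\ge0:f_I(t)\le3/16\}$ and $t_2=\min\{t\ge0:f_I(t)\le1/16\}$.
Each of $S_0$, $I_k$ and $Q$ is a uniformly random subset of $I$. Consider
$f_{S_0}(t_2)$, the $T+2$ values $f_A(t_1)$, the left limit of $f_{S_0}$ at
$t_1$ (if $t_1>0$), and the left limit of $f_Q$ at $t_2$ (if $t_2>0$). Suppose
that none of these estimates is bad.

Then $f_{S_0}(t)>1/8$ for $t<t_1$ and $f_{S_0}(t_2)\le1/8$, so
$t_1\le\hat t\le t_2$. Hence $f_A(\hat t)\le f_A(t_1)\le1/4$. For $t<t_2$ we
have $f_Q(t)>1/32$. Give each $i\in Q$ the fraction $1/(32f_Q(t))$ of the
option that attains $f_i(t)$, if there is one. This is feasible and has value
at least $t/32$. Thus $\opt(Q)\ge t_2/32\ge\hat t/32$.
\end{proof}

If $\hat t=0$, every agent of $Q$ chooses a most valuable option. On the event
of Lemma~\ref{lem:scale} all loads are then at most $f_Q(0)\le1/4$, and we are
done. From now on let $\hat t>0$.

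Let $D_i(\beta)$ be the size vector of an option that attains $u_i(\beta)$,
with ties broken in a fixed way, and let $d_i(\beta)=\E D_i(\beta+\xi_i)$. The
vector $-D_i(\beta)$ is a subgradient of the convex function $u_i$, and it is
the gradient almost everywhere. Hence $\E u_i(\beta+\xi_i)$ is convex and
differentiable, with gradient $-d_i(\beta)$. Comparing the densities of
$\beta+\xi_i$ and $\beta'+\xi_i$ gives, in every coordinate,
\begin{equation}\label{eq:stable}
 d_i(\beta')\le e^{\|\beta-\beta'\|_1/\tau}\,d_i(\beta).
\end{equation}

\begin{definition}
For $0\le k\le T$ let $d^k=\frac{n_1}{|I_k|}\sum_{i\in I_k}d_i$. The
\emph{ideal price vector} $y^k$ is the minimizer over $[0,R]^m$ of
\[
 \frac{n_1}{|I_k|}\sum_{i\in I_k}\E u_i(y+\xi_i)
 +\sum_j\int_0^{y_j}h^k_j(x)\,dx .
\]
Let $s^k_j=\sigma^k_j+|y^k_j-\beta^k_j|$ and $\Phi_k=\sum_js^k_j$.
\end{definition}

The algorithm does not know $y^k$. However, $y^k$ is determined by the
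\emph{history up to round $k$}, by which we mean $S_0,\dots,S_k$ and their
perturbations. We will need the next batch to be representative at this one
point only, so there is no union bound over price vectors. The plan is to show
that $\Phi_k$ decreases geometrically. We first record the properties of the
supply curves, writing $h^k(\beta)=(h^k_j(\beta_j))_j$.

\begin{proposition}\label{prop:supply}
For $0\le k\le T$, the curves $h^k_j$ are increasing and take values in
$[1-5\eps,1-3\eps]$. If $\beta\in[0,R]^m$ and $\Delta_j=|\beta_j-y^k_j|$, then
\[
 (h^k(\beta)-h^k(y^k))\cdot(\beta-y^k)\ \ge\
 \gamma\sum_j\Delta_j\ln(1+\Delta_j/s^k_j).
\]
\end{proposition}
\begin{proof}
The range follows from $|g^k_j|\le\gamma$ and $(T+1)\gamma=\eps$. We claim
that the slope of $h^k_j$ at $x$ is at least
$\gamma/(\sigma^k_j+|x-\beta^k_j|)$. This holds for $k=0$. For $k\ge1$ write
$\sigma=\sigma^k_j$ and $b=|x-\beta^k_j|$. Then
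$\sigma^{k-1}_j+|x-\beta^{k-1}_j|\le2\sigma+b$, so by induction the slope is
at least
\[
 \frac{\gamma}{2\sigma+b}+\frac{2\gamma\sigma}{(2\sigma+b)^2}
 =\frac{\gamma(4\sigma+b)}{(2\sigma+b)^2}\ge\frac{\gamma}{\sigma+b}.
\]
This proves the claim. In particular the slope is at least
$\gamma/(s^k_j+|x-y^k_j|)$. Now integrate between $y^k_j$ and $\beta_j$.
\end{proof}

\begin{lemma}\label{lem:clear}
Suppose that $f_{I_k}(\hat t)\le1/4$, and let $z=d^k(y^k)$. Then
$z_j\le1-3\eps$ for all $j$, and $z_j\ge1-5\eps$ whenever $y^k_j>0$.
\end{lemma}
\begin{proof}
Write $y=y^k$. By optimality, $z_j\ge h^k_j(y_j)\ge1-5\eps\ge1/2$ if $y_j>0$,
and $z_j\le h^k_j(y_j)\le1-3\eps$ if $y_j<R$. It remains to rule out $y_j=R$.
Let $P=y\cdot z$. The two inequalities give $\|y\|_1\le2P$ and
$\|z\|_1\le m+P/R$.

Suppose that at the prices $y+\xi_i$, agent $i$ chooses an option with value
$w$ and size vector $a$. If $w>\hat t\|a\|_\infty$, then
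$y\cdot a\le\|y\|_1f_i(\hat t)$. Otherwise
$(y+\xi_i)\cdot a\le w\le\hat t\|a\|_1$. Since $a_j\le1$, in both cases
\[
 y\cdot a\le\|y\|_1f_i(\hat t)+(\hat t+\tau\ell)\|a\|_1
 +\sum_j\max\{0,|\xi_{ij}|-\tau\ell\}.
\]
The last sum has expectation $m\tau e^{-\ell}\le\hat t/n$, and
$\tau\ell\le\hat t$. Take expectations and sum over $I_k$ with weights
$n_1/|I_k|$. This gives
\[
 P\le\|y\|_1/4+2\hat t\|z\|_1+\hat t\le P/2+P/16+3m\hat t ,
\]
and so $P<7m\hat t$. But $y_j=R$ would imply $P\ge R/2=16m\hat t$.
\end{proof}

The next lemma turns Proposition~\ref{prop:supply} into a bound on
$\ell_1$-distance.

\begin{lemma}\label{lem:distance}
Let $s_1,\dots,s_m>0$ be fixed numbers with sum $\Phi$. Let $\Delta_j\ge0$,
$r_j$ and $Y\ge0$ be random variables such that
$\E\exp(|r_j|/(\theta\gamma))\le2e$ for all $j$, and
\[
 \sum_j\Delta_j\ln(1+\Delta_j/s_j)\le Y+\sum_j\Delta_j|r_j|/\gamma .
\]
Then $\E\sum_j\Delta_j\le\E Y/\zeta+32\zeta\Phi$ for every
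$\zeta\in[\theta,1/2]$.
\end{lemma}
\begin{proof}
Let $V_j=1+|r_j|/(\theta\gamma)$. Since $\zeta V_j\ge\zeta+|r_j|/\gamma$, we
have
\[
 \zeta\sum_j\Delta_j\le Y+\sum_j\Delta_j\big(\zeta V_j-\ln(1+\Delta_j/s_j)\big).
\]
The $j$th term on the right is positive only if
$\Delta_j<s_j(e^{\zeta V_j}-1)$. It is therefore at most
\[
 s_j\zeta V_j(e^{\zeta V_j}-1)\le s_j\zeta^2V_j^2e^{V_j/2}
 \le16e^{-2}s_j\zeta^2e^{V_j}.
\]
The lemma follows from $\E e^{V_j}\le2e^2$.
\end{proof}

\begin{lemma}\label{lem:contract}
Fix a history up to round $k<T$ in which $f_{I_k}(\hat t)\le1/4$. Conditioned
on this history, $\E\Phi_{k+1}\le\frac34\Phi_k$.
\end{lemma}
\begin{proof}
Write $y=y^k$, $y'=y^{k+1}$, $\beta'=\beta^{k+1}$, $h=h^k$ and $g=g^{k+1}$.
Consider three demand vectors at the fixed point $y$:
\[
 z=d^k(y),\qquad
 \hat z=\frac{n_1}{N}\sum_{i\in S_{k+1}}D_i(y+\xi_i),\qquad
 z'=d^{k+1}(y).
\]
Both $S_{k+1}$ and $I_{k+1}$ are uniformly random subsets of $I_k$. So
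$\hat z_j$ and $z'_j$ are estimates with mean $z_j$, and $z_j\le1$ by
Lemma~\ref{lem:clear}. Lemma~\ref{lem:chernoff} with
$\alpha=\theta^2\gamma^2$ and $\lambda=\pm1/(\theta\gamma)$ shows that both
$r=\hat z-z$ and $r=z'-z$ satisfy the moment condition of
Lemma~\ref{lem:distance}.

We first bound $X=\|\beta'-y\|_1$. By the optimality of $\beta'$, the utility
term in Step 4 has a subgradient $-v$ at $\beta'$ such that
$(h(\beta')-v)\cdot(\beta'-y)\le0$. By the optimality of $y$, we have
$(h(y)-z)\cdot(\beta'-y)\ge0$. Since subgradients are monotone,
$(v-\hat z)\cdot(\beta'-y)\le0$. Together these give
\[
 (h(\beta')-h(y))\cdot(\beta'-y)\le(\hat z-z)\cdot(\beta'-y).
\]
Proposition~\ref{prop:supply} and Lemma~\ref{lem:distance}, with $Y=0$ and
$\zeta=\theta$, yield $\E X\le32\theta\Phi_k$.

Next we bound $X'=\|y'-y\|_1$. The same three steps, applied to the program
that defines $y'$, give
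\[
 (h(y')+g(y')-h(y))\cdot(y'-y)\le(z'-z)\cdot(y'-y).
\]
We have $g(y')\cdot(y'-\beta')\ge0$ and $|g_j|\le\gamma$, so
$g(y')\cdot(y'-y)\ge-\gamma X$. Proposition~\ref{prop:supply} and
Lemma~\ref{lem:distance}, now with $Y=X$ and $\zeta=1/320$, yield
$\E X'\le320\,\E X+\Phi_k/10$.

Finally, $\sum_j\sigma^{k+1}_j\le(\Phi_k+X)/2$ and
$\|y'-\beta'\|_1\le X+X'$. Therefore
\[
 \E\Phi_{k+1}\le\Big(\frac12+\frac1{10}+322\cdot32\,\theta\Big)\Phi_k
 \le\frac34\Phi_k . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:train}]
Let $G_k$ be the event that $f_{I_0}(\hat t),\dots,f_{I_k}(\hat t)$ are all at
most $1/4$. It is determined by the history up to round $k$, and
$G_{k+1}\subseteq G_k$. Given $S_0$, Lemma~\ref{lem:contract} and
$\Phi_0\le2mR$ imply
\[
 \E[\Phi_T\mathbf 1_{G_T}]\le(3/4)^T\,2mR\le\eps\tau\delta/4 ,
\]
by the choice of $T$. So, except with probability $(T+5)\delta_0+\delta/4$,
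the conclusion of Lemma~\ref{lem:scale} holds and
$\|\beta^T-y\|_1\le\eps\tau$, where $y=y^T$.

Let $C_j$ be the load that the choices of $Q$ place on resource $j$. Fix a
history up to round $T$ in which $G_T$ holds and
$\|\beta^T-y\|_1\le\eps\tau$. Then $Q$ is a uniformly random subset of $I_T$,
and $C_j$ is an estimate with mean $d^T_j(\beta^T)$. By~\eqref{eq:stable} and
Lemma~\ref{lem:clear}, this mean is at most $e^\eps(1-3\eps)\le1-\eps$. If
$y_j>0$, it is at least $e^{-\eps}(1-5\eps)\ge1-6\eps$. Hence, except with
probability $m\delta_0$,
\begin{equation}\label{eq:loads}
 C_j\le1\ \text{ for all }j,\qquad C_j\ge1-7\eps\ \text{ whenever }y_j>0 .
\end{equation}
Also, all $|\xi_{ij}|$ are at most $\tau\ell$, except with probability
$nme^{-\ell}=\delta/4$. The failure probabilities add up to $\delta$.

Suppose that no failure occurs. Then the choices are feasible. Each agent of
$Q$ maximizes its utility at the prices $\beta^T+\xi_i$, which differ from $y$
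in each coordinate by at most $2\tau\ell\le\eta\,\opt(Q)/(2m)$. Let $x$ be an
optimal solution for $Q$ multiplied by $1-7\eps$, and let $C'_j\le1-7\eps$ be
its loads. Every agent likes its choice at least as much as its share of $x$.
Summing over $Q$, the total value $W$ of the choices satisfies
\[
 W\ge(1-7\eps)\opt(Q)+\sum_jy_j(C_j-C'_j)-2\tau\ell\sum_j(C_j+C'_j).
\]
By~\eqref{eq:loads}, the first sum is nonnegative and the second is at most
$2m$. Thus $W\ge(1-7\eps-\eta)\opt(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n\le1/\eps$, all agents fit and we serve them at price zero without
training. Otherwise apply Theorem~\ref{thm:train} with
$n_0=\lceil\eps n\rceil\le2\eps n$, $n_1=n-n_0$, $\eta=\eps$ and failure
probability $\delta/2$. Its hypothesis follows from condition (2) if $c_*$ is
small enough.

Let $X$ be the value that a fixed optimal solution obtains from the first
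$n_0$ agents. Then $\opt(Q)\ge\opt-X$ and $\E X\le2\eps\,\opt$. So the
expected value of the algorithm is at least $(1-8\eps)(1-2\eps-\delta)\opt$.
Under condition (1), Lemma~\ref{lem:chernoff} with $\lambda=1/w_{\max}$ gives
\[
 \Pr[X>6\eps\,\opt]\le e^{-2\eps\,\opt/w_{\max}}\le\delta^2\le\delta/2 .
\]
Hence the value is at least $(1-14\eps)\opt$ with probability at least
$1-\delta$.
\end{proof}

The programs in Step 4 need not be solved exactly. An $\ell_1$-error of
$\iota$ in $\beta^{k+1}$ adds at most $\iota$ to $X$ in
Lemma~\ref{lem:contract}, and at most $322\iota$ to the bound on
$\E\Phi_{k+1}$. For $\iota=10^{-5}\eps\tau\delta$, this is absorbed by
increasing $T$ by three. The programs are $(\gamma/R)$-strongly convex, so the
ellipsoid method reaches this accuracy in polynomial time when the options are
listed explicitly.

\subsection{Training More Than Once}

\begin{corollary}\label{cor:few}
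Let $\eps\le1/100$ and $L=\ln(m\ln n/\eps^2)$, and let $k\ge1$ satisfy
$2^k-1\le\log_2(1/\eps)$. If $a_{\max}\le c_0\,\eps^{2+1/(2^k-1)}/L^3$, then
an algorithm that posts only $k$ price vectors has expected value
$(1-O(k\eps))\opt$.
\end{corollary}
\begin{proof}
Let $\nu=\eps^{1/(2^k-1)}\le1/2$, and let $\rho_r=\nu^{2^{k+1-r}-1}$ for
$1\le r\le k+1$. Then $\rho_1=\eps$, $\rho_{k+1}=1$ and
$\rho_r=\nu\rho_{r+1}^2$. We suppress the rounding of $\rho_rn$, which affects
only the constants. Phase $r$ consists of the arrivals in
$(\rho_rn,\rho_{r+1}n]$, and owns the fraction
$\phi_r=\rho_{r+1}-\rho_r\ge\rho_r$ of every resource. Serve it by
Theorem~\ref{thm:train}, with $n_0=\rho_rn$, $n_1=\phi_rn$,
$\eta=\delta=\eps$ and accuracy $\eps_r=\eps/\rho_{r+1}\le\sqrt\eps$. The
hypothesis becomes $a_{\max}\le c_0\rho_r\eps_r^2/L^3=c_0\nu\eps^2/L^3$, which
we assumed.

An optimal solution restricted to the phase has expected value $\phi_r\opt$.
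By Lemma~\ref{lem:chernoff}, its loads are all at most $(1+\eps_r)\phi_r$,
except with probability $2me^{-L^3/(4c_0)}\le\eps$. So in expectation the
phase earns at least
$(1-9\eps_r)(\phi_r-2\eps)\opt\ge(\phi_r-11\eps)\opt$. Now sum over $r$.
\end{proof}

The largest admissible $k$ is $O(\log\log(1/\eps))$ and has $\nu\ge1/8$. For
this $k$ it is enough that $B$ be of order $L^3/\eps^2$.

\section{A Dimension-free Competitive Ratio}\label{sec:norm}

In this section we prove Theorem~\ref{thm:norm}. The capacities are again $1$.
From Section~\ref{sec:ptas} we use only Lemma~\ref{lem:chernoff}, and we reuse
some of its letters. Let $\eps=\sqrt{p\kappa}$; we may assume $\eps<1/106$.

For $r\ge0$ let $\alpha_r=\kappa4^{-r}$. An option $(i,o)$ \emph{uses} the
pair $(j,r)$ if $\alpha_{r+1}<a_{ioj}\le\alpha_r$. Its \emph{load on $(j,r)$}
is then $a_{ioj}$, and otherwise it is zero. By the norm bound, for each $r$
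an option uses at most $4^{p(r+1)}$ pairs $(j,r)$. Small entries may thus be
numerous, but their sums are much better concentrated. The algorithm exploits
this by keeping separate accounts for different sizes, so that a small entry
is never blocked by the fluctuations of large ones.

A \emph{level} is an integer $k\ge0$ with $\lambda_k:=4^k\eps\le1$. Let
$b_{rk}=8\eps2^{-r-k}$. We have
\begin{equation}\label{eq:reserve}
 \lambda_kb_{rk}/\alpha_r=8p2^{r+k},\qquad \alpha_r\le b_{rk},\qquad
 \sum_{r,k}b_{rk}\le32\eps .
\end{equation}
When the $t$th agent $i$ arrives, the algorithm does the following.

\begin{enumerate}
\item Compute an optimal solution $x^t$ of the LP on the first $t$ agents with
all capacities $(1-64\eps)t/n$, in a way that does not depend on their order.
Let $\mu^{jr}_t$ be the load of $x^t$ on $(j,r)$, divided by $t$.

\item Draw a \emph{tentative} option, taking $o$ with probability $x^t_{io}$,
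and let $Y^{jr}_t$ be its load on $(j,r)$. Draw $U_t$ uniformly from $[0,1]$,
and put $Z^{jrk}_t=Y^{jr}_t\,\mathbf 1[U_t>\lambda_k]-\mu^{jr}_t$.

\item Call the account $(j,r,k)$ \emph{open} if the sum of $Z^{jrk}_v$ over
every interval of times $v$ before $t$ is at most $b_{rk}$, and \emph{closed}
otherwise. Accept the tentative option if, for each pair $(j,r)$ that it uses,
some account $(j,r,k)$ with $\lambda_k<U_t$ is open.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:norm}}

\begin{lemma}\label{lem:feasible}
The accepted options respect all capacities.
\end{lemma}
\begin{proof}
Fix $(j,r)$. A closed account never reopens, so the times at which $k$ is the
lowest open level form an interval. An option that uses $(j,r)$ and is
accepted in this interval has $U_t>\lambda_k$. The account is still open at
the last time of the interval. So the load accepted on $(j,r)$ in the interval
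exceeds the sum of $\mu^{jr}_t$ over the interval by at most
$b_{rk}+\alpha_r$. Sum over $k$ and $r$. By~\eqref{eq:reserve} and
$\sum_r\mu^{jr}_t\le(1-64\eps)/n$, the load on $j$ is at most $1$.
\end{proof}

\begin{lemma}\label{lem:accept}
Given the agents at times $t,\dots,n$ and the tentative option at time $t$,
this option is accepted with probability at least $1-6\eps$.
\end{lemma}
\begin{proof}
Fix an account $(j,r,k)$ and drop these indices. Let $\omega=\lambda/\alpha$.
Reveal the agents and the random draws at times $v=t-1,\dots,1$, in this
order. Before time $v$ is revealed, the set of the first $v$ agents is known,
and so are $x^v$ and $\mu_v\le1/n$. The $v$th agent is uniform in this set.
Hence $Y_v\mathbf 1[U_v>\lambda]$ lies in $[0,\alpha]$ and has conditional
mean $(1-\lambda)\mu_v$. Conditionally, therefore,
\[
 \E Z_v=-\lambda\mu_v,\qquad
 \E e^{\omega Z_v}\le
 \big(1+\omega(1+\lambda)(1-\lambda)\mu_v\big)e^{-\omega\mu_v}\le1 .
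\]
Let $W_t=0$ and $W_v=\max\{0,W_{v+1}+Z_v\}$. The account is closed at time $t$
exactly when some $W_v$ exceeds $b$. The function
$\psi(w)=e^{\omega w}-1-\omega w$ is nonnegative and vanishes at $0$, so
$\psi(W_v)\le\psi(W_{v+1}+Z_v)$. The conditional mean of the right side is at
most $\psi(W_{v+1})+\omega\lambda/n$. Thus $\psi(W_v)+\omega\lambda v/n$ is a
nonnegative supermartingale as $v$ decreases, with initial value at most
$\omega\lambda$. By the maximal inequality and~\eqref{eq:reserve}, the account
is closed with probability at most
\[
 \frac{\omega\lambda}{\psi(b)}\le2\omega\lambda e^{-\omega b}
 =2p\,4^r16^k\exp(-8p2^{r+k}).
\]

Now fix $k$, and sum over the pairs used by the tentative option. Since
$2p4^r\le4^{p(r+1)}$ and $2^{r+k}\ge1+r+k$, the probability that one of their
level-$k$ accounts is closed is at most
\[
 \sum_{r\ge0}16^{p(r+1)}16^ke^{-8p(1+r+k)}\le e^{-5k}.
\]
The variable $U_t$ is independent of these events. It is at most $\lambda_0$
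with probability $\eps$, and $k$ is the highest level with $\lambda_k<U_t$
with probability at most $4^{k+1}\eps$. So the option is rejected with
probability at most $\eps+\sum_k4^{k+1}\eps e^{-5k}\le6\eps$.
\end{proof}

\begin{lemma}\label{lem:sampleLP}
The expected value of $x^t$ is at least
$(1-64\eps)\big(1-18\eps\sqrt{n/t}\big)\frac tn\,\opt$.
\end{lemma}
\begin{proof}
Let $\nu=t/n$, $\eps'=\eps/\sqrt\nu$ and $b'_r=8\eps'2^{-r}$. We may assume
$\eps'\le1/18$. Let $x^*$ be optimal for the whole instance, let $M_{jr}$ be
its load on $(j,r)$, and let $X_{jr}$ be the part of this load that is due to
the first $t$ agents. For an option $(i,o)$ of one of these agents, let
$\Lambda_{io}$ be the least $\lambda\ge0$ such that
\begin{equation}\label{eq:penalty}
 X_{jr}\le(1+\lambda)\,\nu\,(M_{jr}+b'_r)
\end{equation}
for every pair $(j,r)$ that it uses. The solution
$x'_{io}=x^*_{io}/(1+\Lambda_{io})$ has load at most $\nu(M_{jr}+b'_r)$ on
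each pair. So its load on each resource is at most $\nu(1+16\eps')$.

Condition on $i$ being among the first $t$ agents, and let
$\eps'\le\lambda\le1$. Agent $i$ contributes at most $\alpha_r$ to $X_{jr}$.
The rest of $X_{jr}$ is a sum over a random $(t-1)$-subset of the other
agents, with terms in $[0,\alpha_r]$ and mean at most $\nu M_{jr}$. By
Lemma~\ref{lem:chernoff} with parameter $\lambda/\alpha_r$,
inequality~\eqref{eq:penalty} fails with probability at most
\[
 \exp(1-\lambda\nu b'_r/\alpha_r)=\exp(1-8p2^r\lambda/\eps')
 \le\exp(1-7p(r+1)-\lambda/\eps').
\]
Summing over the pairs used by $(i,o)$ gives
$\Pr[\Lambda_{io}>\lambda]\le e^{-\lambda/\eps'}$. Hence
\[
 \E\frac1{1+\Lambda_{io}}\ge1-\E\min\{1,\Lambda_{io}\}\ge1-2\eps' .
\]
So $x'$ has expected value at least $(1-2\eps')\nu\,\opt$. After
multiplication by $(1-64\eps)/(1+16\eps')$, it is feasible for the LP in
Step 1.
\end{proof}

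The expected value of the tentative option at time $t$ is $1/t$ times the
expected value of $x^t$. By Lemmas~\ref{lem:accept} and~\ref{lem:sampleLP},
the expected value of the algorithm is therefore at least
\[
 (1-6\eps)(1-64\eps)\,\frac{\opt}{n}\sum_{t=1}^n\Big(1-18\eps\sqrt{n/t}\Big)
 \ge(1-6\eps)(1-64\eps)(1-36\eps)\,\opt .
\]
This is at least $(1-106\eps)\opt$. Together with Lemma~\ref{lem:feasible}, it
proves Theorem~\ref{thm:norm}.

\section{Concluding Remarks}

We have shown that one price vector, trained once, is nearly optimal when the
capacities are polylogarithmic in the number of resources. We have also shown
that for unrestricted algorithms, any $\ell_p$-norm of the requests can take
the place of their sparsity.

Several questions remain open. (i) Can $L^3$ in Theorem~\ref{thm:train} be
reduced to a single logarithm, matching the bound of~\cite{FSW} for general
trained rules? (ii) Is polylogarithmic capacity enough when the perturbation
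is infinitesimal? Our bound grows with $\log(1/\eta)$ and says nothing in that
limit. (iii) Can the guarantee of Theorem~\ref{thm:norm} be achieved by posted
item prices?

{\small
\begin{thebibliography}{99}

\bibitem{AD} S.~Agrawal and N.~R. Devanur.
Fast algorithms for online stochastic convex programming. In \emph{SODA}, 2015.

\bibitem{AWY} S.~Agrawal, Z.~Wang, and Y.~Ye.
A dynamic near-optimal algorithm for online linear programming.
\emph{Operations Research}, 62(4), 2014.

\bibitem{AZ} Z.~Allen-Zhu.
How to make the gradients small stochastically: Even faster convex and
nonconvex SGD. In \emph{NeurIPS}, 2018.

\bibitem{BGM} R.~Bassily, C.~Guzm\'an, and M.~Menart.
Private algorithms for stochastic saddle points and variational inequalities:
Beyond Euclidean geometry. arXiv:2411.05198, 2024.

\bibitem{CQT} C.~Chekuri, K.~Quanrud, and M.~R. Torres.
$\ell_1$-sparsity approximation bounds for packing integer programs.
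In \emph{IPCO}, 2019.

\bibitem{DH} N.~R. Devanur and T.~P. Hayes.
The AdWords problem: Online keyword matching with budgeted bidders under
random permutations. In \emph{ACM EC}, 2009.

\bibitem{FSW} M.~Faw, S.~Singla, and Y.~Wang.
Online allocation using few samples. arXiv:2609.17343, 2026.

\bibitem{FHKMS} J.~Feldman, M.~Henzinger, N.~Korula, V.~S. Mirrokni, and
C.~Stein. Online stochastic packing applied to display ad allocation.
In \emph{ESA}, 2010. arXiv:1001.5076.

\bibitem{Foster} D.~J. Foster, A.~Sekhari, O.~Shamir, N.~Srebro,
K.~Sridharan, and B.~Woodworth. The complexity of making the gradient small in
stochastic convex optimization. In \emph{COLT}, 2019.

\bibitem{GSW} R.~Ghuge, S.~Singla, and Y.~Wang.
Single-sample and robust online resource allocation. In \emph{STOC}, 2025.

\bibitem{GM} A.~Gupta and M.~Molinaro.
How the experts algorithm can help solve LPs online.
\emph{Mathematics of Operations Research}, 41(4):1404--1431, 2016.

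\bibitem{KV} A.~Kalai and S.~Vempala.
Efficient algorithms for online decision problems.
\emph{J. Comput. Syst. Sci.}, 71(3), 2005.

\bibitem{KRTV} T.~Kesselheim, K.~Radke, A.~T\"onnis, and B.~V\"ocking.
Primal beats dual on online packing LPs in the random-order model.
\emph{SIAM J. Comput.}, 47(5):1939--1964, 2018.

\bibitem{Kleinberg} R.~Kleinberg.
A multiple-choice secretary algorithm with applications to online auctions.
In \emph{SODA}, 2005.

\bibitem{MR} M.~Molinaro and R.~Ravi.
Geometry of online packing linear programs. arXiv:1204.5810, 2012.

\bibitem{PRCS} V.~Perchet, P.~Rigollet, S.~Chassang, and E.~Snowberg.
Batched bandit problems. \emph{Annals of Statistics}, 44(2), 2016.

\bibitem{TW} Y.~Teng and Y.~Wang.
Learning anonymous pricing for online resource allocation.
arXiv:2606.26651, 2026.

\end{thebibliography}}

\end{document}
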